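\documentclass[10pt,reqno]{amsart}
\usepackage{a4,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{thmintro}{Theorem}
\newtheorem*{corintro}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\g{{\mathfrak g}}
\def\h{{\mathfrak h}}
\def\n{{\mathfrak n}}
\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Ad{{\rm Ad}}
\def\ad{{\rm ad}}
\def\re{{\rm Re}\,}
\def\im{{\rm Im}\,}

\begin{document}

\title{The complexification of an invariant Stein domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected real Lie group whose complexification $G^\C$ acts on a Stein manifold $Z$, and let $D$ be a $G$-invariant Stein domain in $Z$. Assume that no quotient of the Lie algebra of $G$ is simple of Hermitian type. We prove that the local $G^\C$-action on $D$ has a universal globalization, which is a Stein Riemann domain over $Z$. In particular, the extended domain $G^\C\cdot D$ is Stein whenever $D$ is orbit-connected. For every other group $G$ this is false. The result contains the extended future tube theorem, and it implies that complexification commutes with the passage to the envelope of holomorphy. It rests on an extension of Kiselman's minimum principle to the same class of groups. We also prove that an action of a simple linear group on a Stein manifold either is proper or extends to $G^\C$.
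\end{abstract}

\maketitle

\section{Introduction}

Let $\g$ be a real Lie algebra, let $G^\C$ be the simply connected complex Lie group with Lie algebra $\g^\C$, and let $G$ be its connected subgroup with Lie algebra $\g$. Suppose that $G^\C$ acts holomorphically on a Stein manifold $Z$. A $G$-invariant domain $D\subset Z$ then has two natural enlargements, its envelope of holomorphy $\widehat D$ and the \emph{extended domain} $G^\C\cdot D$. One calls $D$ \emph{orbit-connected} if all the sets
$$\{a\in G^\C\ :\ a\cdot z\in D\},\qquad z\in Z,$$
are connected. In that case the invariant holomorphic functions on $D$ continue to $G^\C\cdot D$. This raises the question, formulated for general groups by P. Heinzner in \cite{Hei98}, of when the extended domain of a Stein domain is Stein.

The best known instance comes from quantum field theory. There $G$ is the Lorentz group and $D$ is a product of future tubes, which is orbit-connected by \cite{HaWi57}. The Steinness of $G^\C\cdot D$ was the extended future tube conjecture. It was proved by X.-Y. Zhou \cite{Zho98} in dimension four (see also \cite{Hei98}) and by P. Heinzner and P. Sch\"utzdeller \cite{HeSc03} in higher dimension. Recently M. Kukol \cite{Kuk26} treated the same domain under a unipotent subgroup of the Lorentz group.

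For arbitrary $D$, the answer is positive if $G$ is compact, by Heinzner's complexification theorem \cite{Hei91}. For non-compact groups the main tool has been the minimum principle of C. O. Kiselman \cite{Kis78}. It was extended by J.-J. Loeb \cite{Loe85} from $\R^n$ to the groups for which $G^\C$ carries an invariant, strictly plurisubharmonic function that is exhaustive modulo $G$. No non-compact semisimple group has this property. Accordingly, the criteria in \cite{Zho98} and \cite{Hei98} require an invariant, strictly plurisubharmonic function on $D$ with suitable exhaustion properties, and for the future tube these are checked by explicit computation. In \cite{Zho02} the question is related to an invariant form of Cartan's extension theorem for non-compact groups.

If $D$ is not orbit-connected, the extended domain has to be replaced by the universal globalization of the local $G^\C$-action (\cite{Pal57}, \cite{HeIa97}, \cite{CIT00}). Its existence is tied to the univalence of equivariant Riemann domains (cf. \cite{CoLo86}). This was one motivation for the work of L. Geatti and A. Iannuzzi on invariant envelopes of holomorphy in $G^\C/K^\C$, carried out in rank one in \cite{GeIa08} and inside the Kr\"otz--Opdam domain $\Xi^+$ of a Hermitian symmetric space in \cite{GeIa16}. Both papers point out non-univalent Stein Riemann domains for Hermitian groups.

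Here we settle the question for every Lie algebra. Recall that a non-compact real simple Lie algebra is \emph{Hermitian} if its maximal compact subalgebras have non-trivial center. We say that $\g$ \emph{has no Hermitian quotient} if no simple factor of $\g/{\rm rad}(\g)$ is Hermitian.

\begin{thmintro}
{\rm (i)} Assume that $\g$ has no Hermitian quotient, and let $D$ be a $G$-invariant Stein domain in a Stein $G^\C$-manifold $Z$. Then $D$ embeds as an orbit-connected domain in a Stein, $G^\C$-equivariant Riemann domain $D^*\to Z$, to which every $G$-equivariant holomorphic map from $D$ into a $G^\C$-manifold extends. If $D$ is orbit-connected in $Z$, then $D^*=G^\C\cdot D$, so that the extended domain is Stein.

\noindent
{\rm (ii)} Assume that $\g$ has a Hermitian quotient. Then $G^\C\times\C^2$ contains an orbit-connected, $G$-invariant Stein domain whose extended domain is not Stein.
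\end{thmintro}

In (i) the action need not be proper and no plurisubharmonic function is assumed to exist. The statement holds as well for equivariant Stein Riemann domains over $Z$, and it has the following consequences.

\begin{corintro}
Assume that $\g$ has no Hermitian quotient, and let $D$ be a $G$-invariant domain in a Stein $G^\C$-manifold.

\noindent
{\rm (i)} If $D$ is orbit-connected, the envelope of holomorphy of $G^\C\cdot D$ is $(\widehat D)^*$.

\noindent
{\rm (ii)} If $D$ is Stein and $\g$ is semisimple, then $\mathcal O(D)^G$ is the algebra of a Stein space, and invariant holomorphic functions on invariant analytic subsets of $D$ extend invariantly to $D$.
\end{corintro}

We deduce the theorem from a minimum principle for $G$-equivariant, locally Stein Riemann domains $\Omega$ over $G^\C\times S$, where $S$ is a manifold of parameters (Theorem \ref{MINIMUM}). When it is stated for Riemann domains, this principle is stable under group extensions. So the essential case is that of a non-compact simple group, and there the proof has three steps.

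First, unless the action on $\Omega$ extends to $G^\C$, a curve $t\mapsto \exp(it\xi)\cdot y$, with $\xi\in\g$, cannot run in $\Omega$ for a time longer than $\pi/|\re\alpha|$, for any eigenvalue $\alpha$ of $\ad\,\xi$. These curves cover geodesics of the pseudo-Riemannian symmetric space $G\backslash G^\C$, and the bound excludes conjugate points. Second, geodesic segments whose ends keep away from the boundary of $\Omega$ cannot escape to infinity. This is where Hermitian groups are ruled out. It follows that the components of the fibers over $S$ are geodesically convex, and that the boundary distance provides an exhaustion of them modulo $G$. Third, the boundary distances of sublevel sets yield strictly convex invariant functions. Thus $\Omega$ itself supplies the functions which are missing on $G^\C$, and Kiselman's argument applies.

The boundary distance is used in the manner of A. Hirschowitz \cite{Hir74}. The second step follows the pattern of the Hadamard--Cartan theorem of J. K. Beem and P. E. Parker \cite{BePa89}, combined with the averaging argument from the theory of invariant cones \cite{Vin80}. The threshold $\pi$ is familiar from the Glaser--Streater theorem for the Lorentz group \cite{Str62} and from the affine group of the line (cf. \cite{Loe85}, \cite{BeNe25}).

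The same tools show that, for every simple $\g$, a $G$-action on a connected Stein manifold either is proper or extends to $G^\C$ (Theorem \ref{PROPER}). So properness, the property for which $\Xi^+$ is maximal (cf. \cite{GeIa16}), holds on every invariant Stein domain which is not $G^\C$-invariant.

Section 2 fixes the notation and contains the bound on the length of geodesics. Section 3 deals with the geometry of the fibers of $\Omega$, and Section 4 with the minimum principle. The main theorem and its consequences are in Section 5.

\section{Preliminaries}

The groups $G\subset G^\C$ are as in the introduction. Thus $G$ is the identity component of the fixed point group of the conjugation $\sigma$ of $G^\C$, and in particular it is closed. The manifold $G^\C$ is Stein (\cite{MaMo60}). All actions are by biholomorphisms, and $G^\C$-actions are holomorphic. Plurisubharmonic functions may be identically $-\infty$.

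A \emph{Riemann domain} over a complex manifold $Z$ is a Hausdorff complex manifold, possibly disconnected, with a local biholomorphism to $Z$. We call it Stein if its components are Stein, and \emph{locally Stein} if every point of $Z$ has a neighborhood with Stein preimage. We use two classical theorems. A locally Stein Riemann domain over a Stein manifold is Stein (\cite{DoGr60}). A Riemann domain over $\C^n$ with boundary distance $d$ is Stein if and only if $-\log d$ is plurisubharmonic (\cite{Oka53}). Recall also that, in a Stein manifold, open sublevel sets of continuous plurisubharmonic functions are Stein, and so are preimages of Stein open sets under holomorphic maps.

The first lemma is well known (cf. \cite{HaWi57}, \cite{Hei91}).

\begin{lemma}\label{UNIVERSAL}
Let $X$ be an orbit-connected, $G$-invariant domain in a $G^\C$-manifold. Every $G$-equivariant holomorphic map $f$ from $X$ to a $G^\C$-manifold has a unique $G^\C$-equivariant holomorphic extension to $G^\C\cdot X$.
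\end{lemma}

\begin{proof}
For $z\in G^\C\cdot X$, the map $a\mapsto a^{-1}f(a\cdot z)$ is holomorphic on the connected set $\{a: a\cdot z\in X\}$ and invariant under left translations by $G$. Hence it is constant, and its value defines the extension at $z$.
\end{proof}

Denote by $\g_\pi$ the open set of those $\xi\in\g$ such that $|\re\alpha|<\pi$ for all eigenvalues $\alpha$ of $\ad\,\xi$. The next lemma is a variant of known results on the injectivity of the exponential map (cf. \cite{LaTi66}).

\begin{lemma}\label{POLAR}
Let $\g$ be semisimple or equal to $\R$. Then the map $G\times\g_\pi\to G^\C$, $(g,\xi)\mapsto ge^{i\xi}$, is a diffeomorphism onto an open set.
\end{lemma}

\begin{proof}
We may assume that $\g$ is semisimple. In the right trivialization of $TG^\C$, the differential at $(e,\xi)$ is
$$(\gamma,\eta)\mapsto \gamma+\frac{e^{i\,\ad\,\xi}-1}{\ad\,\xi}\,\eta .$$
Its imaginary part is $\frac{\sin \ad\,\xi}{\ad\,\xi}\eta$, so it is invertible for $\xi\in\g_\pi$.

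Suppose that $ge^{i\xi}=g'e^{i\xi'}$. Applying $a\mapsto\sigma(a)^{-1}a$ we get $e^{2i\xi}=e^{2i\xi'}$. Thus $e^{2i\,\ad\,\xi}$ fixes $\xi'$. Since $(e^{2i\,\ad\,\xi}-1)/\ad\,\xi$ is invertible, $[\xi,\xi']=0$, and so $e^{2i(\xi-\xi')}=e$. As $G^\C$ is simply connected, $\mu:=(\xi-\xi')/\pi$ lies in the coroot lattice of some Cartan subalgebra of $\g^\C$. The eigenvalues of $\ad(\xi-\xi')$ are differences of eigenvalues of $\ad\,\xi$ and $\ad\,\xi'$. Therefore $|\beta(\mu)|<2$ for every root $\beta$.

If $\mu\ne0$, write it as a sum of coroots $\beta_1^\vee+\dots+\beta_k^\vee$, with $k$ minimal. Then $\beta_1(\beta_j^\vee)\ge0$ for all $j$, since otherwise $\beta_1^\vee+\beta_j^\vee$ would be a coroot or zero. This gives $\beta_1(\mu)\ge2$, a contradiction. Hence $\xi=\xi'$ and $g=g'$.
\end{proof}

\medskip\noindent
{\bf Flows on Stein manifolds.}
Let $\zeta$ be a holomorphic vector field on a complex manifold $X$, with flow $e^{t\zeta}x$. Let $r(\zeta,x)\in(0,\infty]$ be the radius of the largest disc around $0\in\C$ on which $t\mapsto e^{t\zeta}x$ is defined. If the real flow of a field $\xi$ is complete, let $b(\xi,x)\in(0,\infty]$ be the supremum of those $T$ such that $e^{it\xi}x$ is defined for $0\le t\le T$. Then $z\mapsto e^{z\xi}x$ is holomorphic on the strip $-b(-\xi,x)<\im z<b(\xi,x)$. When the field varies in a finite dimensional space, $r$ and $b$ are jointly lower semicontinuous. We include a proof of the following known fact (cf. \cite{Hir74}, \cite{For96}), since the argument is needed again.

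\begin{lemma}\label{FLOWS}
If $X$ is Stein, then $-\log r(\zeta,\cdot)$ and $-b(\xi,\cdot)$ are plurisubharmonic.
\end{lemma}

\begin{proof}
Let $f:\overline\Delta\to X$ and $h:\overline\Delta\to\C$ be holomorphic near the closed unit disc. We claim:
\begin{itemize}
\item[$(*)$] if the curve $s\mapsto e^{sh(z)\zeta}f(z)$ is defined on $[0,1]$ for all $z\in\partial\Delta$, then it is so for all $z\in\overline\Delta$.
\end{itemize}
Otherwise the minimum $s_0$ over $\overline\Delta$ of the existence times is at most $1$. For $s<s_0$, the discs $z\mapsto e^{sh(z)\zeta}f(z)$ have their boundaries in a fixed compact set. So they lie in its holomorphically convex hull, which is compact. Then all the curves continue beyond $s_0$, a contradiction.

Let $P$ be a polynomial. If $\re P<\log r(\zeta,f)$ on $\partial\Delta$, apply $(*)$ to $h=e^{i\vartheta+P}$, for all real $\vartheta$, to obtain the same inequality at $0$. If $0<\im P<b(\xi,f)$ on $\partial\Delta$, apply $(*)$ to $h=P$ and $\zeta=\xi$, to obtain $\im P(0)<b(\xi,f(0))$. The mean value inequalities follow.
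\end{proof}

Now let $G$ act on $X$, and regard the elements of $\g^\C$ as holomorphic vector fields. We call the curves $t\mapsto e^{it\xi}x$, for $\xi\in\g$, \emph{geodesics}. One has $g\,e^{it\xi}x=e^{it\Ad_g\xi}gx$, and hence
\begin{equation}\label{HOMOG}
b(\Ad_g\xi,gx)=b(\xi,x),\qquad b(t\xi,x)=b(\xi,x)/t\quad (t>0).
\end{equation}
A subharmonic function on a strip which depends only on $\im z$ is convex or identically $-\infty$. So the same is true of an invariant plurisubharmonic function along a geodesic. We call the action \emph{complete} if it extends to a $G^\C$-action on $X$.

\begin{prop}\label{PI}
Let $\g$ be simple and let $G$ act on a connected Stein manifold $X$. If $b(\xi,x)\,|\re\alpha|>\pi$ for some $x\in X$, some $\xi\in\g$ and some eigenvalue $\alpha$ of $\ad\,\xi$ with $\re\alpha\neq0$, then the action is complete.
\end{prop}

\begin{proof}
The spectrum of $\ad\,\xi$ is symmetric, so we may assume that $\nu:=\re\alpha>0$. Let $\zeta\in\g^\C$ be an eigenvector for $\alpha$ and set
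$$\rho(y):=\min_{\vartheta\in\R}\ b\big(\re(e^{i\vartheta}\zeta),y\big).$$
This function is positive and lower semicontinuous, and $-\rho$ is plurisubharmonic by Lemma \ref{FLOWS}. By (\ref{HOMOG}) one has $\rho(e^{s\xi}y)=e^{\nu s}\rho(y)$ for real $s$.

Choose $0<\nu'<\nu$ with $\pi/\nu'<b(\xi,x)$. The function $u(z):=\rho(e^{z\xi}x)$ is superharmonic near the closed strip $0\le\im z\le\pi/\nu'$, on which $u(z)\ge c\,e^{\nu\re z}$ for some $c>0$. Given $M>0$, for all large $R$ the inequality
$$u(z)\ge M\big(\im e^{\nu'z}-e^{-\nu'R}\big)$$
holds on the boundary of the rectangle $|\re z|\le R$ in the strip, and therefore inside it. Letting $R\to\infty$ and then $M\to\infty$, we find that $u=\infty$ on the open strip. Hence $u\equiv\infty$ and $\rho(x)=\infty$.

The hypothesis is an open condition on $x$. So $\rho=\infty$ on an open set, and hence on $X$. This means that the real flow of $iE$ is complete for some non-zero $E\in\g$. Since $\Ad_GE$ spans $\g$, the real Lie algebra $\g^\C$ is spanned by complete vector fields. A finite dimensional Lie algebra generated by complete vector fields integrates to an action of the simply connected group (\cite{Pal57}, Ch.\,IV). The statement follows.
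\end{proof}

\section{Equivariant Riemann domains over $G^\C\times S$}

Let $S$ be a complex manifold, let $G$ act on $G^\C\times S$ by left translations on the first factor, and let
$$p:\Omega\to G^\C\times S$$
be a $G$-equivariant Riemann domain. The action on $\Omega$ is free and proper. A \emph{leaf} of $\Omega$ is a connected component of a set $p^{-1}(G^\C\times\{s\})$. Leaves are $G$-invariant. Denote by $\Omega^\flat$ the space of leaves, with the quotient topology, and by $\ell:\Omega\to\Omega^\flat$ the projection.

A compact path in a leaf over $s$ can be displaced to a path over any nearby point $s'$, with the same image in $G^\C$. Hence $\ell$ is open and $\Omega^\flat\to S$ is a local homeomorphism. So $\Omega^\flat$ is a Riemann domain over $S$ as soon as it is Hausdorff, that is, as soon as the relation of lying on the same leaf is closed. For a function $\Phi$ on $\Omega$ we define $\Phi^\flat$ on $\Omega^\flat$ by taking the infimum on each leaf.

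In the rest of this section $S$ is a ball in $\C^n$, with $n\ge0$.

\medskip\noindent
{\bf The boundary distance.}
We view $\Omega$ as a Riemann domain over the Lie group $G^\C\times\C^n$. Give its Lie algebra $\h$ a Hermitian norm extending that of $\C^n$. By the Campbell--Hausdorff formula there are $0<\varepsilon_0\le1\le c$ such that
$$e^ve^w=e^{m(v,w)},\qquad |m(v,w)|\le |w|+c|v|\qquad\hbox{for }|v|,|w|\le\varepsilon_0,$$
with $m$ holomorphic and $m(v,0)=v$. Let $\delta(y)$ be the largest number in $(0,\varepsilon_0]$ such that, for all $v\in\h$ with $|v|<\delta(y)$, the path $p(y)e^{tv}$, $0\le t\le1$, has a lift starting at $y$. Denote the endpoint of this lift by $y*v$. It is holomorphic in $(y,v)$, and $g(y*v)=(gy)*v$ for $g\in G$.

\begin{lemma}\label{DELTA}
{\rm (i)} The function $\delta$ is $G$-invariant and continuous, and $\delta(y*v)\ge\delta(y)-c|v|$.

\noindent
{\rm (ii)} If $\delta$ is bounded away from $0$ on a curve $\gamma:[0,T)\to\Omega$ and $p\circ\gamma$ has a limit at $T$, then so does $\gamma$.

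\noindent
{\rm (iii)} If $\Omega$ is Stein, then $-\log\delta$ is plurisubharmonic.
\end{lemma}

\begin{proof}
(i) If $|w|+c|v|<\delta(y)$, then $y*m(v,tw)$ lifts the path $p(y*v)e^{tw}$. This proves the inequality. Continuity follows, because $(y*v)*(-v)=y$ for small $v$. Invariance is clear.

(ii) For $t_1$ close to $T$ and $t\ge t_1$, write $p(\gamma(t))=p(\gamma(t_1))e^{v(t)}$, with $v(t)$ small and convergent. By uniqueness of lifts, $\gamma(t)=\gamma(t_1)*v(t)$.

(iii) Lift the left-invariant fields $v\in\h$ to $\Omega$. Then $\delta=\min\{\varepsilon_0,\min_{|v|=1}r(v,\cdot)\}$, and Lemma \ref{FLOWS} applies.
\end{proof}

For $y\in\Omega$ consider the open, star-shaped set
$$\omega_y:=\{\xi\in\g\ :\ b(\xi,y)>1\}.$$

\begin{lemma}\label{CLOSURE}
Assume that $-\log\delta$ is plurisubharmonic. Let $y_j\to y$ and $\xi_j\to\xi$, with $\xi_j\in\omega_{y_j}$. If $\delta\ge\delta_0>0$ at all the points $y_j$ and $e^{i\xi_j}y_j$, then $\xi\in\omega_y$ and $\delta(e^{it\xi}y)\ge\delta_0$ for $0\le t\le1$.
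\end{lemma}

\begin{proof}
By convexity of $-\log\delta$ along geodesics, $\delta(e^{it\xi_j}y_j)\ge\delta_0$ for $0\le t\le1$. The inequality passes to the limit for all such $t$ with $t<b(\xi,y)$. By Lemma \ref{DELTA}(ii), the case $b(\xi,y)\le1$ cannot occur.
\end{proof}

\medskip\noindent
{\bf Convexity of the leaves.}
We say that we are in the \emph{basic case} if $S$ is a ball, $\Omega$ is connected and Stein, and one of the following holds:
\begin{itemize}
\item[(a)] $\g=\R$;
\item[(b)] $\g$ is compact and simple;
\item[(c)] $\g$ is non-compact, simple and not Hermitian, and the action on $\Omega$ is not complete.
\end{itemize}
In the basic case one has
\begin{equation}\label{INSIDE}
\omega_y\subset\g_\pi\qquad\hbox{for all }y\in\Omega .
\end{equation}
This is trivial in (a) and (b), and follows from Proposition \ref{PI} in (c).

Define a left $G$-invariant plurisubharmonic function $\kappa\ge0$ on $G^\C$ as follows. In (a) take $\kappa(z)=(\im z)^2$. In (b) take $\kappa(a)={\rm tr}(a^*a)$, in a faithful representation of $G^\C$ in which $G$ is unitary. In (c) take $\kappa=0$. Pull $\kappa$ back to $\Omega$ and set
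$$\phi:=\kappa-\log\delta .$$
This function is continuous, non-negative, invariant and plurisubharmonic.

\begin{lemma}\label{COMPACT}
{\bf (Compactness lemma).} In the basic case, let $y_j\to y$ and $\xi_j\in\omega_{y_j}$, and assume that $\phi(e^{i\xi_j}y_j)$ is bounded. Then a subsequence of $\xi_j$ converges to an element of $\omega_y$.
\end{lemma}

\begin{proof}
There is $\delta_0>0$ such that $\delta\ge\delta_0$ at the ends of the segments $e^{it\xi_j}y_j$, $0\le t\le 1$, and hence along them. By Lemma \ref{CLOSURE} it suffices to show that $\xi_j$ is bounded. In (a) and (b) this follows from the bound on $\kappa$ and the polar decomposition of $G^\C$.

In (c), suppose that $|\xi_j|\to\infty$ and $\xi_j/|\xi_j|\to\xi$ along a subsequence. Let $\mathcal R$ be the set of those $y'\in\Omega$ such that $e^{it\xi}y'$ is defined for all $t\ge0$ and $\delta$ is bounded away from $0$ on this ray. Lemma \ref{CLOSURE}, applied to $T\xi_j/|\xi_j|$ for every $T>0$, shows that $y\in\mathcal R$.

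A convex function on $[0,\infty)$ which is bounded above is non-increasing. So $\delta$ is non-decreasing on the ray issuing from any $y'\in\mathcal R$. If $|v|<\delta(y')/2c$, the curve $(e^{it\xi}y')*v$ is therefore defined for all $t\ge0$. It is the ray issuing from $y'*v$, and on it $\delta\ge\delta(y')/2$. Hence $y'*v\in\mathcal R$. Since $\delta$ is continuous and positive, this shows that $\mathcal R$ is open and closed. Thus $\mathcal R=\Omega$.

For $\eta\in\g$, let $D_\eta$ be the derivative along the flow $e^{it\eta}$. It depends linearly on $\eta$. We have shown that $D_\xi\delta\ge0$ in the sense of distributions. By invariance, $D_\eta\delta\ge0$ for all $\eta\in\Ad_G\xi$. Let $K$ be a maximal compact subgroup of $G$. As $\g$ is not Hermitian, $K$ fixes no non-zero vector of $\g$, and so
$$\int_K D_{\Ad_k\eta}\,\delta\ dk=0 .$$
For $\eta\in\Ad_G\xi$ the integrand is non-negative and continuous in $k$, whence $D_\eta\delta=0$. These elements $\eta$ span $\g$. Therefore $\delta$ is constant on every geodesic, and $b\equiv\infty$ by Lemma \ref{DELTA}(ii). By Proposition \ref{PI} the action is complete, contrary to (c).
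\end{proof}

\begin{prop}\label{LEAVES}
In the basic case the following holds.

\noindent
{\rm (i)} The leaf through $y$ is $\{ge^{i\xi}y: g\in G,\ \xi\in\omega_y\}$, and $p$ is injective on it.

\noindent
{\rm (ii)} The space $\Omega^\flat$ is Hausdorff.

\noindent
{\rm (iii)} For $Q\subset\Omega^\flat$ compact and $R\in\R$, the set $\{\phi\le R\}\cap\ell^{-1}(Q)$ is compact modulo $G$.
\end{prop}

\begin{proof}
Write $y\sim y'$ if $y'=ge^{i\xi}y$, with $g\in G$ and $\xi\in\omega_y$. This relation is closed. Indeed, let $y_j\to y$ and $g_je^{i\xi_j}y_j\to y'$. By Lemma \ref{COMPACT} we may assume that $\xi_j\to\xi\in\omega_y$. Projecting to $G^\C$, we see that $g_j$ converges to some $g\in G$. Then $y'=ge^{i\xi}y$.

By (\ref{INSIDE}) and Lemma \ref{POLAR}, the set $\{y':y\sim y'\}$ is open in the leaf through $y$, and $p$ is injective on it. Being closed as well, it is the whole leaf. This proves (i) and (ii). For (iii), choose a compact set $Q'\subset\Omega$ with $\ell(Q')\supset Q$. By (i), a sequence in $\{\phi\le R\}\cap\ell^{-1}(Q)$ has the form $g_je^{i\xi_j}y_j$, with $y_j\in Q'$, and Lemma \ref{COMPACT} applies.
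\end{proof}

\section{The minimum principle}

This section is devoted to the following result. For $G=\R^n$ and domains with connected fibers it is Kiselman's theorem.

\begin{theorem}\label{MINIMUM}
Assume that $\g$ has no Hermitian quotient. Let $S$ be a complex manifold and let $p:\Omega\to G^\C\times S$ be a locally Stein, $G$-equivariant Riemann domain. Then

\noindent
{\rm (i)} $p$ is injective on every leaf;

\noindent
{\rm (ii)} $\Omega^\flat$ is a locally Stein Riemann domain over $S$;

\noindent
{\rm (iii)} if $\Phi$ is an invariant plurisubharmonic function on $\Omega$, then $\Phi^\flat$ is plurisubharmonic on $\Omega^\flat$.
\end{theorem}

We first prove it in the basic case, and then reach the general statement by two reductions.

\medskip\noindent
{\bf Strictly convex functions.}
Assume that we are in the basic case. Fix a set
\begin{equation}\label{SUBLEVEL}
C=\{\phi\le R\}\cap\ell^{-1}(Q),
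\end{equation}
with $Q$ compact. Let $u$ be an invariant plurisubharmonic function, bounded below, on an invariant neighborhood of $C$. Take a smooth radial function $\chi\ge0$ on $\h$, with compact support and integral $1$, and define the \emph{regularizations}
$$u_j(y):=\int_\h u\big(y*(v/j)\big)\,\chi(v)\,dv .$$
Since $C$ is compact modulo $G$, for large $j$ they are defined on a fixed invariant neighborhood of $C$. They are smooth, invariant and plurisubharmonic. They decrease to $u$, because $t\mapsto u(y*tv)$ is subharmonic.

\begin{lemma}\label{STRICT}
There is a smooth, invariant, plurisubharmonic function $\theta\ge0$ near $C$ such that $D_\xi^2\theta>0$ on $C$, for every non-zero $\xi\in\g$.
\end{lemma}

\begin{proof}
Let $r'$ be the function $r$ of the invariant Stein open set $\Omega':=\{\phi<R+1\}$. Fix $y\in C$ and $\xi\ne0$. Let $I$ be the maximal interval around $0$ on which $e^{it\xi}y$ is defined and lies in $\Omega'$. By Lemma \ref{COMPACT} it is bounded.

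Write $p(y)=(a,s)$ and consider the left-invariant field $v:=(\Ad_{a^{-1}}\xi,0)$. Since $ae^{z\Ad_{a^{-1}}\xi}=e^{z\xi}a$, its integral curve through $y$ is $z\mapsto e^{z\xi}y$. Therefore
$$r'(v,e^{it\xi}y)={\rm dist}(t,\partial I),\qquad t\in I.$$
Choose a small real $\tau$ which is not the midpoint of $I$, and set
$$u(y'):=1/r'\big(v,\,y'*(i\tau v)\big).$$
By Lemma \ref{FLOWS} this is a non-negative, invariant, plurisubharmonic function near $C$. The function $u(e^{it\xi}y)=1/{\rm dist}(t+\tau,\partial I)$ is differentiable at $t=0$, with non-zero derivative. It is the limit of the convex functions $u_j(e^{it\xi}y)$, so $D_\xi u_j(y)\ne0$ for some $j$.

The function $u_j^2$ is smooth, invariant and plurisubharmonic near $C$. Hence $D^2_\eta (u_j^2)\ge0$ everywhere, for all $\eta$, while
$$D_\xi^2(u_j^2)(y)\ge2\,(D_\xi u_j(y))^2>0 .$$
The last inequality persists near $(y,\xi)$. Now write $C=G\cdot C_0$, with $C_0$ compact. A finite sum $\theta$ of such functions satisfies $D^2_\xi\theta(y)>0$ for all $y\in C_0$ and $|\xi|=1$. By invariance it has the required property.
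\end{proof}

\begin{prop}\label{BASIC}
Theorem \ref{MINIMUM} holds in the basic case.
\end{prop}

\begin{proof}
By Proposition \ref{LEAVES}, statement (i) holds and $\Omega^\flat$ is a Riemann domain.

We prove (iii). The functions $\max\{\Phi,-k\}+\phi/k$ decrease to $\Phi$ as $k\to\infty$, and their infima on the leaves decrease to $\Phi^\flat$. So we may assume that $\Phi\ge\phi/k-k$ for some $k$. Let $Q\subset\Omega^\flat$ be a closed coordinate ball over which $\ell$ has a continuous section, with compact image $T$. It suffices to show that $\Phi^\flat$ is plurisubharmonic in the interior of $Q$.

Choose $M>\max_T\Phi$, and then $R>\max_T\phi$ with $R/k-k>M$. Let $C$ be as in (\ref{SUBLEVEL}), and let $C_s$ be its intersection with the leaf $s\in Q$. Using the regularizations $\Phi_j$ of $\Phi$ and Lemma \ref{STRICT}, set
$$F_j:=\Phi_j+\theta/j,\qquad \Psi_j(s):=\min_{C_s}F_j .$$
Since $\Phi>M$ on $\{\phi\ge R\}$, the functions $\Psi_j$ decrease to $\Phi^\flat$ on $Q$. For large $j$ one has $F_j<M$ on $T$, by compactness, so the minimum is attained in $\{\phi<R\}$. We fix such a $j$ and show that $\Psi_j$ is plurisubharmonic.

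Let $s_1$ be an interior point of $Q$ and let $y_1$ be a minimum point of $F_j$ on $C_{s_1}$. Identify a neighborhood of $y_1$ with a neighborhood of $p(y_1)=(a_1,s_1)$. The map $(\xi,s)\mapsto G\cdot(e^{i\xi}a_1,s)$ defines local coordinates on $G\backslash\Omega$. At $(0,s_1)$ the Hessian of $F_j$ in the variable $\xi$ is $\xi\mapsto D_\xi^2F_j(y_1)$, which is positive definite. By the implicit function theorem, $F_j(\cdot,s)$ has a critical point $\xi(s)$ which depends smoothly on $s$ and satisfies $\xi(s_1)=0$.

By Proposition \ref{LEAVES}(i), this point is joined by a geodesic to every $G$-orbit in $C_s$. The geodesic stays in $C_s$, because $\phi$ is convex along it, and $F_j$ is convex along it too. So the critical point is a minimum point, and $\Psi_j(s)=F_j(\xi(s),s)$ is smooth near $s_1$.

Let $A:\C^n\to\g^\C$ be the complex linear map whose imaginary part is the differential of $\xi$ at $s_1$. The holomorphic section
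$$h(s):=\big(e^{A(s-s_1)}a_1,\ s\big)$$
has $\xi$-coordinate $\xi(s)+O(|s-s_1|^2)$. As $\xi(s)$ is critical, it follows that
$$F_j(h(s))=\Psi_j(s)+O(|s-s_1|^4).$$
Thus $\Psi_j$ has at $s_1$ the same Levi form as the plurisubharmonic function $F_j\circ h$. This proves (iii).

Finally we show that $\Omega^\flat$ is Stein. Let $d$ be its boundary distance over $\C^n$. By (iii), the function $\Psi:=(-\log\delta)^\flat$ is plurisubharmonic. The map $w\mapsto\ell(y*(0,w))$ lifts a ball of radius $\delta(y)$ to $\Omega^\flat$, so that $d\ge e^{-\Psi}$. By the maximum principle, $d$ is bounded away from $0$ on every family of discs whose boundaries lie in a compact set. This is enough to prove $(*)$ of Lemma \ref{FLOWS} for the constant vector fields on $\Omega^\flat$. As in that lemma, it follows that $-\log d$ is plurisubharmonic. Hence $\Omega^\flat$ is Stein.
\end{proof}

\medskip\noindent
{\bf Reduction 1.}
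The first reduction removes the conditions on $S$ and $\Omega$.

\begin{prop}\label{RED1}
Theorem \ref{MINIMUM} holds if $\g=\R$, or if $\g$ is simple and not Hermitian.
\end{prop}

\begin{proof}
The statement is local in $S$ and concerns each component of $\Omega$ separately. So we may assume that $S$ is a ball and that $\Omega$ is connected and Stein. By Proposition \ref{BASIC}, only the case of a complete action of a non-compact simple group remains.

In that case $p$ is $G^\C$-equivariant. Hence $\Omega\cong G^\C\times\Omega_e$, where $\Omega_e:=p^{-1}(\{e\}\times S)$ is Stein, and $\Omega^\flat\cong\Omega_e$. This gives (i) and (ii). Let $\xi$ be the semisimple element of a standard $\mathfrak{sl}(2,\R)$-triple in $\g$, so that $e^{2\pi i\xi}=e$. For $\eta\in\Ad_G\xi$ the geodesics $e^{it\eta}y$ are periodic, and by convexity $\Phi$ is constant on them. Together with $G$, the groups $e^{i\R\eta}$ generate $G^\C$. So $\Phi$ is constant on the leaves, and (iii) follows.
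\end{proof}

\medskip\noindent
{\bf Reduction 2.}
The second reduction deals with group extensions. Let $\n$ be an ideal of $\g$, with corresponding connected subgroups $N\subset G$ and $N^\C\subset G^\C$. Since $G^\C$ is simply connected, $N^\C$ is closed, and both $N^\C$ and $L^\C:=G^\C/N^\C$ are simply connected.

\begin{prop}\label{RED2}
Assume that $G\cap N^\C=N$. If the conclusions of Theorem \ref{MINIMUM} hold for $\n$ and for $\g/\n$, then they hold for $\g$.
\end{prop}

\begin{proof}
Over a small open set $U\subset L^\C$, the group $G^\C$ is $N^\C$-equivariantly biholomorphic to $N^\C\times U$. Apply the theorem for $\n$, with parameter space $U\times S$. It shows that the components of the fibers of $\Omega\to L^\C\times S$ form a locally Stein Riemann domain
$$p':\Omega'\to L^\C\times S .$$
Moreover, $p$ is injective on each of these components, and the infimum $\Phi'$ of $\Phi$ on them is plurisubharmonic on $\Omega'$.

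The group $G$ acts on $\Omega'$, and $N$ acts trivially. By assumption, $G/N$ is the connected subgroup $L$ of $L^\C$ with Lie algebra $\g/\n$. Thus $p'$ is $L$-equivariant and $\Phi'$ is $L$-invariant. Over each $s\in S$, the map $\Omega\to\Omega'$ is open and surjective, with connected fibers. So the leaves of $\Omega$ are the preimages of the leaves of $\Omega'$. Hence $\Omega^\flat=(\Omega')^\flat$ and $\Phi^\flat=(\Phi')^\flat$, and (ii) and (iii) follow from the theorem for $\g/\n$.

If two points of a leaf of $\Omega$ have the same image under $p$, they have the same image in $\Omega'$, by (i) for $\g/\n$. Then they coincide, by (i) for $\n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MINIMUM}]
We argue by induction on $\dim\g$. By Proposition \ref{RED1} we may assume that $\g$ is not simple and that $\dim\g>1$. If $\g$ is semisimple, let $\n$ be a simple ideal. Then $N^\C$ and $N$ are direct factors of $G^\C$ and $G$. Otherwise, let $\n$ be a non-zero, proper, abelian ideal. Then $N^\C\cong\n^\C$, and its $\sigma$-fixed points form $N$. In both cases $G\cap N^\C=N$, and neither $\n$ nor $\g/\n$ has a Hermitian quotient. So Proposition \ref{RED2} applies.
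\end{proof}

\section{The main theorem}

We now prove the theorem of the introduction, in the setting of Riemann domains. As in \cite{Pal57} and \cite{HeIa97}, the globalization is constructed as a space of leaves.

\begin{theorem}\label{MAIN}
{\rm (i)} Assume that $\g$ has no Hermitian quotient. Let $Z$ be a $G^\C$-manifold and let $q:X\to Z$ be a connected, locally Stein, $G$-equivariant Riemann domain. Then there is a locally Stein, $G^\C$-equivariant Riemann domain $q^*:X^*\to Z$ which contains $X$ as an orbit-connected, $G$-invariant domain, with $X^*=G^\C\cdot X$ and $q^*|_X=q$. Every $G$-equivariant holomorphic map from $X$ to a $G^\C$-manifold extends to $X^*$. If $Z$ is Stein, then $X^*$ is Stein.

\noindent
{\rm (ii)} Assume that $\g$ has a Hermitian quotient, and let $G^\C$ act on the first factor of $G^\C\times\C^2$ by left translations. Then there is an orbit-connected, $G$-invariant Stein domain $D$ with $G^\C\cdot D=G^\C\times(\C^2\setminus\{0\})$.
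\end{theorem}

\begin{proof}
(i) Let $G$ act on $\Omega:=G^\C\times X$ by $g(a,x)=(ga,gx)$, and define
$$p:\Omega\to G^\C\times Z,\qquad p(a,x):=(a,\,a^{-1}q(x)).$$
This map is $G$-equivariant when $G$ acts only on the first factor of $G^\C\times Z$. It is the composition of ${\rm id}\times q$ with an automorphism of $G^\C\times Z$, so it is a locally Stein Riemann domain. By Theorem \ref{MINIMUM}(ii), applied with $S=Z$,
$$X^*:=\Omega^\flat,\qquad q^*(\ell(a,x)):=a^{-1}q(x),$$
is a locally Stein Riemann domain over $Z$. It is connected, and it is Stein if $Z$ is.

For $h\in G^\C$, the map $(a,x)\mapsto(ah^{-1},x)$ sends leaves over $z$ to leaves over $hz$. This defines a holomorphic $G^\C$-action on $X^*$ for which $q^*$ is equivariant. Set $\iota(x):=\ell(e,x)$. Since $q^*\circ \iota=q$, the map $\iota$ is a local biholomorphism. It is $G$-equivariant, because leaves are $G$-invariant:
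$$g\cdot \iota(x)=\ell(g^{-1},x)=\ell(e,gx).$$
If $\iota(x)=\iota(x')$, then $(e,x)$ and $(e,x')$ lie on the same leaf and have the same image under $p$. By Theorem \ref{MINIMUM}(i), $x=x'$. So $\iota$ identifies $X$ with an invariant domain in $X^*$.

From $\ell(a,x)=a^{-1}\iota(x)$ we see that $X^*=G^\C\cdot X$. The same identity shows that, for $z\in X^*$, the set $\{a:a\cdot z\in X\}$ is the projection to $G^\C$ of the leaf $z$. Hence $X$ is orbit-connected, and Lemma \ref{UNIVERSAL} gives the extension property.

\smallskip
(ii) Let $\mathcal B$ be the bounded symmetric domain of a Hermitian quotient of $\g$, embedded in its compact dual $Y$. The group $G^\C$ acts transitively on the simply connected flag manifold $Y$, and $G$ preserves $\mathcal B$. The domain $\mathcal B$ is Stein, and it is relatively compact in an open subset of $Y$ biholomorphic to $\C^m$. Let $f:\C^2\setminus\{0\}\to\mathbb P^1\to Y$ be induced by a rational curve in $Y$, and set
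$$D:=\{(a,w)\in G^\C\times(\C^2\setminus\{0\})\ :\ a\cdot f(w)\in\mathcal B\}.$$
The orbit maps $G^\C\to Y$ are fiber bundles with connected fibers. So the slice of $D$ over each $w\neq0$ is non-empty and connected. Hence $D$ is an orbit-connected invariant domain, and its extended domain is as stated.

Let $a_0\in G^\C$. The compact curve parametrized by $a_0\cdot f$ is not contained in $\overline{\mathcal B}$. So there are $w_0\ne0$ and a Stein neighborhood $U$ of $a_0$ such that $a\cdot f(w_0)\notin\overline{\mathcal B}$ for all $a\in U$. Then $D\cap(U\times\C^2)$ is the preimage of $\mathcal B$ under a holomorphic map defined on the Stein manifold $U\times(\C^2\setminus\C w_0)$. Thus $D$ is locally Stein, and hence Stein.
\end{proof}

In the next three corollaries, $\g$ has no Hermitian quotient and $Z$ is a Stein $G^\C$-manifold.

\begin{cor}\label{EXTENDED}
If $D\subset Z$ is an orbit-connected, $G$-invariant Stein domain, then $G^\C\cdot D=D^*$ is Stein. The domain $G^\C\cdot D$ is still Stein if the action factors through $G^\C/\Gamma$, with $\Gamma$ discrete, and orbit-connectedness is assumed only with respect to $G^\C/\Gamma$.
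\end{cor}

\begin{proof}
The fiber of $q^*:D^*\to G^\C\cdot D$ over $z$ is the set of components of $\{a\in G^\C:a\cdot z\in D\}$. In the first case $q^*$ is therefore bijective. In the second case $\Gamma$ acts on $D^*$, transitively on the fibers of $q^*$, so that $q^*$ is a covering. Over a coordinate ball of $Z$, the boundary distances of $D^*$ and of $G^\C\cdot D$ then agree. Hence $G^\C\cdot D$ is locally Stein.
\end{proof}

By \cite{Ros63}, the envelope of holomorphy of a domain in $Z$ is a Stein Riemann domain over $Z$. Holomorphic maps into Stein manifolds extend to it, and so do group actions. For compact groups, the univalence criterion in the next corollary is due to Zhou \cite{Zho94}.

\begin{cor}\label{ENVELOPES}
Let $D\subset Z$ be an orbit-connected, $G$-invariant domain, and let $W$ be the envelope of holomorphy of $G^\C\cdot D$. Then $W\cong(\widehat D)^*$ over $Z$. In particular $\widehat D$ is a domain in $W$, and it is univalent if $W$ is.
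\end{cor}

\begin{proof}
By Lemma \ref{UNIVERSAL}, the map $D\to(\widehat D)^*$ extends to $G^\C\cdot D$. It extends further to $W$, because $(\widehat D)^*$ is Stein. Conversely, $D\to W$ extends equivariantly to $\widehat D$, and then to $(\widehat D)^*$. Both compositions are the identity on $D$, and hence everywhere.
\end{proof}

\begin{cor}\label{CARTAN}
Assume that $\g$ is semisimple, and let $D\subset Z$ be a $G$-invariant Stein domain.

\noindent
{\rm (i)} There are a Stein space $Y$ and a surjective holomorphic map $D\to Y$ which identifies $\mathcal O(Y)$ with $\mathcal O(D)^G$.

\noindent
{\rm (ii)} Every invariant holomorphic function $f$ on an invariant, closed analytic subset $A$ of $D$ extends to an invariant holomorphic function on $D$.
\end{cor}

\begin{proof}
(i) One has $\mathcal O(D)^G=\mathcal O(D^*)^{G^\C}$. A reductive group acting on a Stein manifold has a Stein categorical quotient, whose holomorphic functions are the invariant ones (\cite{Sno82}). Let $Y$ be this quotient of $D^*$. As $D$ meets every $G^\C$-orbit, it maps onto $Y$.

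(ii) Let $x\in A$. The set $\{a:a\cdot x\in A\}$, formed in $D^*$, is analytic in the connected manifold $\{a:a\cdot x\in D\}$ and contains $G$. So the two sets coincide, and $f(a\cdot x)=f(x)$ on them. It follows that $A^*:=G^\C\cdot A$ meets each translate $a\cdot D$ in $a\cdot A$. Thus $A^*$ is a closed analytic subset of $D^*$, and $f$ extends to a $G^\C$-invariant holomorphic function on it. Extend this function to the Stein manifold $D^*$ and average over a maximal compact subgroup of $G^\C$.
\end{proof}

\medskip\noindent
{\bf Proper actions.}
Theorem \ref{MAIN} makes no claim about Stein $G$-manifolds which are not spread over a $G^\C$-manifold. The following result applies to all of them, and it includes the Hermitian groups.

\begin{theorem}\label{PROPER}
Let $\g$ be simple. An action of $G$ on a connected Stein manifold $X$ is proper or complete.
\end{theorem}

\begin{proof}
Suppose that the action is not proper. By the Cartan decomposition of $G$, there are a convergent sequence $x_j$ in $X$ and elements $g_j=e^{H_j}$, with $H_j\to\infty$ in a closed Weyl chamber, such that $g_jx_j$ converges. Let $\beta$ be the highest restricted root. Take a Hermitian norm on $\g^\C$ for which the operators $\ad\,H_j$ are self-adjoint. Then
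$$\lambda_j:=e^{\beta(H_j)}=\|\Ad_{g_j^{-1}}\|\to\infty .$$
Let $E\in\g^\beta$ and $F\in\g^{-\beta}$ be the nilpotent elements of a standard $\mathfrak{sl}(2,\R)$-triple.

The diagonal infinitesimal action of $\g^\C$ foliates $G^\C\times X$. The maximal integral manifold $\Omega_j$ through $y_j:=(e,g_jx_j)$ is a $G$-equivariant Riemann domain over $G^\C$. The lift to it of a left-invariant field $v$ is the restriction of the field $(v,\Ad_av)$ on the Stein manifold $G^\C\times X$. Hence
$$\delta(a,x)=\min\big\{\varepsilon_0,\ \min_{|v|=1}r(\Ad_av,x)\big\},$$
and $-\log\delta$ is plurisubharmonic on $\Omega_j$, by Lemma \ref{FLOWS}.

Fix $\epsilon>0$ so small that the points $e^{itE}x_j$, $|t|\le\epsilon$, are defined and lie in a compact set. Put $T_j:=\epsilon\lambda_j$. The geodesic $e^{itE}y_j=(e^{itE},g_je^{itE/\lambda_j}x_j)$ is defined for $|t|\le T_j$. On compact sets $r(\zeta,x)\,|\zeta|$ is bounded away from $0$. So, by invariance of $\delta$, there are $c_0,c_1>0$ such that
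$$\delta(y_j)\ge c_0,\qquad \delta(e^{iT_jE}y_j)=\delta(e^{i\epsilon E}g_j^{-1},e^{i\epsilon E}x_j)\ge c_1/\lambda_j .$$
Set $\tau:=4|F|/c_0$. Since $-\log\delta$ is convex along the geodesic and $(\log\lambda_j)/T_j\to0$, we can fix $j$ such that $T_j>\tau$ and $\delta(e^{i\tau E}y_j)>c_0/2$. Then the points
$$y^-:=e^{-i\tau E}y_j,\qquad y(s):=(e^{i\tau E}y_j)*(isF),\quad 0\le s\le s_0:=3/(2\tau),$$
are defined in $\Omega_j$. A computation in $SL(2,\C)$ gives $e^{i\tau E}e^{isF}e^{i\tau E}=e^{i\xi(s)}$, where
$$\xi(s)=\frac{\vartheta}{\sin\vartheta}\big(\tau(2-\tau s)E+sF\big),\qquad \cos\vartheta=1-\tau s,\quad 0\le\vartheta\le\frac{2\pi}3 .$$
Thus $p(y(s))=e^{i\xi(s)}p(y^-)$.

Consider the set of those $s\in[0,s_0]$ for which $\xi(s)\in\omega_{y^-}$ and $e^{i\xi(s)}y^-=y(s)$. It contains $0$. It is open by uniqueness of lifts, and closed by Lemma \ref{CLOSURE}. So it contains $s_0$, and $b(\xi(s_0),\cdot)>1$ at the image of $y^-$ in $X$. As $\ad\,\xi(s_0)$ has the eigenvalue $2\vartheta=4\pi/3$, the action is complete by Proposition \ref{PI}.
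\end{proof}

\begin{remark}
Let $\g=\mathfrak{so}(1,d)$, with $d\ge3$, and let $D$ be a product of future tubes in $\C^{d+1}$. It is convex, and it is orbit-connected (\cite{HaWi57}, \cite{HeSc03}). So Corollary \ref{EXTENDED} gives the theorems of \cite{Zho98} and \cite{HeSc03} in these dimensions.

It also gives that of \cite{Kuk26}. Indeed, let $N$ be a connected unipotent subgroup, and write $a\in N^\C$ as $a=ue^{i\eta}$, with $u\in N$ and $\eta\in\n\subset\g_\pi$. If $z$ and $a\cdot z$ lie in $D$, Proposition \ref{LEAVES}(i) and Lemma \ref{POLAR} show that $e^{it\eta}z\in D$ for $0\le t\le1$. Hence $D$ is orbit-connected for $N$.
\end{remark}

\begin{remark}
The map $D^*\to G^\C\cdot D$ need not be injective, even for convex $D$. Let $SL(3,\R)$ act by congruence on the domain $D$ of complex symmetric $3\times3$ matrices with positive definite real part. The invariant function $\log\det$ takes the values $\pm i\pi$ at the matrices $e^{\pm i\pi/3}I$, which lie on the same $SL(3,\C)$-orbit.
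\end{remark}

\begin{remark}
Let $\g$ be simple and Hermitian, and let $X$ be Stein. Then Theorem \ref{MAIN}(i) remains true, provided that there is no non-zero $\xi\in\g$ whose flow $e^{it\xi}$ is defined on all of $X$ for all $t\ge0$. Indeed, in the proof of Lemma \ref{COMPACT} the assumption on $\g$ is used only after it has been shown that $\mathcal R=\Omega$. In the situation of Theorem \ref{MAIN} this gives $b(\xi,\cdot)=\infty$ on an open subset of $X$, and hence on $X$, by Lemma \ref{FLOWS}. So, for simple groups, a semigroup of imaginary flows acting on $X$ is the only obstruction.
\end{remark}

\end{document}
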